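# Classical and quantum completeness of closed Lorentzian manifolds are equivalent exactly in dimension two

Claude

*Autonomous unpublished manuscript*

**Abstract.** A conjecture of Colin de Verdière and Le Bihan predicts that the wave operator of a closed pseudo-Riemannian manifold is essentially self-adjoint if and only if the metric is geodesically complete. We prove this for every closed Lorentzian surface. We disprove both implications in every dimension at least three and every indefinite signature. We also settle the Romero–Sánchez conjecture that null completeness of a compact Lorentzian manifold implies completeness: it is true in dimension two and false in all higher dimensions.

## 1. Introduction

Manifolds are connected and metrics are $C^\infty$. For a closed pseudo-Riemannian manifold $(M,g)$, let $\Box=\operatorname{div}\operatorname{grad}$. We say that $\Box$ is *ESA* if it is essentially self-adjoint on $C^\infty(M)$. Equivalently, $C^\infty(M)$ is dense in $D_{\max}=\{u\in L^2:\Box u\in L^2\}$ for the graph norm.

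Colin de Verdière and Le Bihan [CL] conjectured that a symmetric second-order operator on a closed manifold is ESA if and only if its Hamiltonian flow is complete. For $\Box$, this is the geodesic flow. Romero and Sánchez [RS] conjectured that a null complete compact Lorentzian manifold is complete; see also [Me, §1.2].

### Previously known results

For Lorentzian tori, [CL] proves two results. If a closed null leaf has holonomy not infinitely tangent to the identity, then $g$ is incomplete and $\Box$ is not ESA. If $g$ is smoothly conformal to a flat metric, then $\Box$ is ESA. This leaves open infinitely degenerate closed leaves, and minimal null foliations that cannot be smoothly linearized, which occur for Liouville rotation numbers.

Taira [T] proved the equivalence for real principal type operators on the circle. Kassel–Kobayashi [KK] and Mehdi–Olbrich [MO] proved ESA for classes of locally symmetric spaces; [MO], from July 2026, presents the equivalence as a conjecture. Kamiński [Ka] found a complete spacetime on which ESA fails, but it is not compact.

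On the classical side, Carrière and Rozoy [CR] proved (c)⇒(d) of Theorem 1 below for tori, and a generic converse. Sánchez [S] treated tori with a Killing field.

### New results

A closed Lorentzian surface $M$ has a finite covering torus $\widehat M$ on which the null directions are spanned by vector fields $X_+,X_-$ (see §2). A nowhere vanishing vector field on a torus is of **rotation type** if, after multiplication by a positive function, it takes the form

$$X=\partial_\tau+b(\tau,x)\partial_x,\qquad (\tau,x)\in\mathbb T^2,\quad \mathbb T=\mathbb R/\mathbb Z, \tag{1}$$

in global coordinates, and its return map $f$ to $\{\tau=0\}$ is topologically conjugate to a rotation. There is no arithmetic condition on the rotation number.

**Theorem 1.** *For a closed Lorentzian surface, the following are equivalent:*

- (a) *$\Box$ is essentially self-adjoint;*
- (b) *$g$ is geodesically complete;*
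- (c) *$g$ is null geodesically complete;*
- (d) *$X_+$ and $X_-$ are both of rotation type.*

In particular, completeness of closed Lorentzian surfaces is a conformal invariant.

**Theorem 2.** *In every dimension $n\ge3$ and every indefinite signature there is a closed manifold carrying metrics $g_1,g_2$ with the following properties.*

1. *$\Box_{g_1}$ is ESA, but $g_1$ has incomplete timelike, null and spacelike geodesics.*
2. *$g_2$ is geodesically complete, but $\Box_{g_2}$ is not ESA.*

*Both metrics can be chosen arbitrarily $C^\infty$-close to a flat metric.*

**Theorem 3.** *In every dimension $n\ge3$ there is a closed real-analytic Lorentzian manifold that is timelike and null complete but not spacelike complete.*

### Method

The proof of (d)⇒(a) starts from an idea of Berti, Feola, Procesi and Terracina [BFPT, §7]. They use Szegő projectors to split a wave operator into two transport operators, up to harmless commutators, and straighten each by its own diffeomorphism.

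We make the same splitting with microlocal projectors. Their global straightening requires small coefficients and Diophantine conditions, and in our setting it may not exist. We therefore straighten each characteristic family only up to a closest return time, where the distortion is bounded, and spread the resulting error along the orbit (Proposition 8).

The examples in Theorems 2 and 3 are separate constructions. They show that the restriction to surfaces cannot be removed.

We write $A\asymp B$ if $A/B$ is bounded above and below by positive constants.

## 2. The null fields

Let $M$ be a closed Lorentzian surface. The null half-lines in $TM$ form a four-sheeted cover of $M$. Each such half-line $l$ has a unique partner $l^*$ with $g(l,l^*)>0$. The commuting involutions $l\mapsto-l$ and $l\mapsto l^*$ generate a group acting simply transitively on the fibres.

Let $\widehat M$ be a component of this cover and $G$ its deck group. On $\widehat M$ there are null fields $X_\pm$, pointing along $l$ and $l^*$, with $g(X_+,X_-)=1$. Hence $\widehat M$ is a torus. A nontrivial element of $G$ either exchanges the two null foliations or sends each $X_\pm$ to a negative multiple of itself. At most one element is of the second kind.

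The Levi-Civita connection satisfies $\nabla X_\pm=\pm\,\omega\otimes X_\pm$ for a one-form $\omega$. Taking the trace gives

$$\omega(X_+)=\operatorname{div}X_+ . \tag{2}$$

The dual metric is $X_+\otimes X_-+X_-\otimes X_+$. Since $\int du\wedge dv=0$, we have $\int X_+u\,X_-v\,d\mathrm{vol}=\int X_-u\,X_+v\,d\mathrm{vol}$. Therefore

$$\Box=-2X_-^*X_+=-2X_+^*X_- . \tag{3}$$

Let $X$ be a vector field with flow $\varphi_s$. An open arc $J$ transverse to $X$ is **wandering** if $(s,x)\mapsto\varphi_s(x)$ is injective on $\mathbb R\times J$. The following dichotomy is classical.

**Lemma 4.** *A smooth nowhere vanishing vector field on a torus is of rotation type or has a wandering arc.*

*Proof.* If there is no closed orbit, there is a global closed cross-section [KH, §14.2]. Its return map has no periodic point, so by Denjoy's theorem it is conjugate to an irrational rotation. Normalizing the return time to $1$ gives (1).

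Otherwise, cut the torus along a closed orbit. This orbit is essential, so we obtain an annulus, to which Poincaré–Bendixson theory applies.

Suppose all orbits are closed. Each meets a transverse arc of the annulus at most once, so all holonomies are trivial. The orbits are then the fibres of an oriented circle bundle over a circle. A section gives (1) with $f=\mathrm{id}$.

Suppose some orbit is not closed. It spirals to a closed orbit, and meets a short transversal to that orbit in a monotone sequence $y_1,y_2,\dots$. For large $m$, the successive returns of the arc $(y_m,y_{m+1})$ are the disjoint arcs $(y_{m+i},y_{m+i+1})$. This arc is wandering. ∎

The implication (b)⇒(c) is trivial. By Lemma 4, Theorem 1 follows from Propositions 5, 6 and 7.

## 3. Wandering arcs

**Proposition 5.** *If $X_+$ or $X_-$ has a wandering arc, then $M$ is null incomplete and $\Box$ is not ESA on $M$.*

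*Proof.* By symmetry, let $J$ be wandering for $X_+$. Its saturation $U$ is open and invariant. It has coordinates $(s,x)\in\mathbb R\times J$ with $X_+=\partial_s$. Write $d\mathrm{vol}=m\,ds\,dx$ on $U$.

By (2), $\nabla_{X_+}X_+=(\partial_s\log m)X_+$, so $m^{-1}X_+$ is a geodesic field. Since $U$ has finite volume, $\int_{\mathbb R}m(s,x)\,ds<\infty$ for almost every $x$. For such $x$, the null geodesic has finite affine length and unbounded velocity. It is therefore incomplete.

To disprove ESA on $M$ itself, we first shrink $J$. Suppose $\sigma\in G$ reverses $X_+$. It cannot preserve a non-closed orbit, because it would have a fixed point there. So if $x_0\in J$ and $\sigma(x_0)\in U$, then $\sigma(x_0)$ lies on the orbit of some $x_1\in J$ with $x_1\ne x_0$. In that case we replace $J$ by a small neighbourhood of $x_0$. In either case we obtain $\sigma U\cap U=\emptyset$.

Choose a real nonzero $h\in C_c^\infty(J)$. Choose a smooth $\theta$ with $\theta(s)=0$ for $s\le 1/3$ and $\theta(s)=1$ for $s\ge2/3$. Put

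$$u=\theta(s)h'(x),\qquad v=h(x),\qquad F=\theta'(s)h'(x)$$

on $U$, and extend these functions by zero. Then $u,v$ are bounded and $F\in C_c^\infty(U)$.

Everywhere on $\widehat M$ we have $v\circ\varphi_s=v$ and $u\circ\varphi_s-u=\int_0^sF\circ\varphi_{s'}\,ds'$. Thus $X_+v=0$ and $X_+u=F$ as distributions. By (3), $\Box v=0$ and $\Box u=-2X_-^*F\in C_c^\infty(U)$. Since $dx(X_-)\,d\mathrm{vol}=\pm ds\,dx$ with a constant sign,

$$\langle\Box u,v\rangle=-2\int F\,X_-v\,d\mathrm{vol}=\mp2\int_J h'(x)^2\,dx\ne0 .$$

For $\sigma\in G\setminus\{1\}$ we have $\langle\Box u,v\circ\sigma\rangle=0$. Indeed, either $X_-(v\circ\sigma)=0$, or $v\circ\sigma$ vanishes on $U$.

The sums $u_G=\sum_\sigma u\circ\sigma$ and $v_G=\sum_\sigma v\circ\sigma$ descend to elements of $D_{\max}$ on $M$. They satisfy $\langle\Box u_G,v_G\rangle\neq0=\langle u_G,\Box v_G\rangle$. So $\Box$ is not symmetric on $D_{\max}$ and is not ESA. ∎

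## 4. Rotation type implies completeness

**Proposition 6.** *If $X_+$ and $X_-$ are of rotation type, then $g$ is geodesically complete.*

*Proof.* We use a shadowing argument in the spirit of Denjoy and Schwartz. Suppose $\gamma:[0,T)\to\widehat M$ is an inextendible geodesic with $T<\infty$. Write $\dot\gamma=\alpha X_++\beta X_-$.

The product $\alpha\beta$ is constant, and $|\alpha|+|\beta|\to\infty$ as $t\to T$. Hence one of the two, say $|\alpha|$, tends to infinity. Rescale $X_\pm$ by reciprocal nowhere vanishing functions so that $\alpha\to+\infty$ and $X_+$ has the form (1).

Write $d\mathrm{vol}=m\,d\tau\,dx$ and set $r=1/(m\alpha)$ along $\gamma$. Then $r\to0$ and $\dot\gamma=\alpha\,(X_++O(r^2))$. The geodesic equation gives $\dot\alpha=-\alpha\,\omega(\dot\gamma)$. By (2), $\omega(X_+)=b_x+X_+\log m$.

Lift $(\tau,x)$ to $\mathbb R^2$ and use $\tau$ as the parameter near $t=T$. We obtain

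$$\frac{dx}{d\tau}=b(\tau,x)+O(r^2),\qquad \frac{d\log r}{d\tau}=b_x(\tau,x)+O(r^2),\qquad \frac{dt}{d\tau}\asymp r. \tag{4}$$

Since $\log r\to-\infty$ with bounded derivative, $\tau\to\infty$. Since $T<\infty$, we have $\int^\infty r\,d\tau<\infty$.

Let $y$ solve $dy/d\tau=b(\tau,y)$, and put $\zeta=(y-x)/r$. As long as $|\zeta|\le2$, (4) gives

$$\frac{d\zeta}{d\tau}=\frac{b(\tau,y)-b(\tau,x)-b_x(\tau,x)(y-x)}{r}+O(r)=O(r).$$

Take a large integer $\tau_0$ and let $y_\pm$ be the solutions with $\zeta(\tau_0)=\pm1$. Both satisfy $|\zeta|\le2$ for all $\tau\ge\tau_0$, so $|y_+-y_-|\le4r\to0$.

Thus two distinct points of the circle have asymptotic $f$-orbits. This is impossible for a map conjugate to a rotation. ∎

## 5. Rotation type implies essential self-adjointness

**Proposition 7.** *If $X_+$ and $X_-$ are of rotation type, then $\Box$ is ESA on $M$.*

An $L^2$ solution of $\Box u=\pm iu$ on $M$ lifts to $\widehat M$, so it suffices to work on $\widehat M$.

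### 5.1. Separating the two characteristic families

Let $D_\pm=\{u\in L^2:X_\pm u\in H^1\}$, with norm $\|u\|_{L^2}+\|X_\pm u\|_{H^1}$. By (3), both spaces embed continuously in $D_{\max}$. We claim that

$$D_{\max}=D_++D_- . \tag{5}$$

The characteristic sets $\Sigma_\pm=\{\xi\ne0:\xi(X_\pm)=0\}$ are disjoint. Choose pseudodifferential operators $\Pi_\pm$ of order zero with $\Pi_++\Pi_-=1$, such that the microsupport of $\Pi_\pm$ misses $\Sigma_\mp$.

We use microlocal elliptic regularity [DZ, Appendix E]: if $B$ has order zero, $P$ has order $k$ and is elliptic on the microsupport of $B$, and $Pw\in L^2$, then $Bw\in H^k$.

Let $u\in D_{\max}$. Since $X_-^*(X_+u)\in L^2$, we get $\Pi_+X_+u\in H^1$. The commutator $[X_+,\Pi_+]=-[X_+,\Pi_-]$ has order zero, and its microsupport misses both $\Sigma_+$ and $\Sigma_-$. The operator $\Box$ is elliptic there, so $[X_+,\Pi_+]u\in H^2$.

Hence $\Pi_+u\in D_+$. Likewise $\Pi_-u\in D_-$, which proves (5).

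It remains to show that $C^\infty$ is dense in each of $D_\pm$. These spaces do not change when $X_\pm$ is multiplied by a positive function. We can therefore treat each family in its own coordinates (1). Write $D_X$ for the corresponding space.

### 5.2. Reduction to the circle

Let $Tv=v\circ f^{-1}$. Define the Hilbert space

$$\mathcal D_f=\{v\in L^2(\mathbb T):(1-T)v\in H^1(\mathbb T)\},$$

with squared norm $\|v\|_{L^2}^2+\|(1-T)v\|_{H^1}^2$.

**Proposition 8.** *Let $f$ be a smooth orientation-preserving circle diffeomorphism that is topologically conjugate to a rotation. Then $H^1(\mathbb T)$ is dense in $\mathcal D_f$.*

Approximation by regular coboundaries, for arbitrary irrational rotation number, was studied in [AK, NT]. Here we must approximate the rough solution $v$ as well as its coboundary.

*Proof of Proposition 7, assuming Proposition 8.* Write the flow of (1) as $\varphi_\tau(0,x)=(\tau,f_\tau(x))$. For $u\in D_X$, set $U(\tau,x)=u(\tau,f_\tau(x))$. Then $F=\partial_\tau U$ is locally in $H^1$, and $U(\tau+1,x)=U(\tau,f(x))$.

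In particular, $v=U(0,\cdot)$ is well defined in $L^2(\mathbb T)$. It satisfies $v\circ f-v=\int_0^1F\,d\tau\in H^1(\mathbb T)$, so $v\in\mathcal D_f$.

With $\theta$ as in §3, define an extension operator in these straightened coordinates by

$$Ev=v+\theta(\tau)(v\circ f-v),\qquad 0\le\tau\le1 .$$

On both sides of the cut $\tau=0$, this is the flow-invariant extension of $v$. So $E:\mathcal D_f\to D_X$ is bounded and maps $H^1(\mathbb T)$ into $H^1(\mathbb T^2)$. Moreover,

$$u-Ev=\int_0^\tau F\,d\tau'-\theta(\tau)\int_0^1F\,d\tau'$$

is in $H^1$ on the cylinder and vanishes at both ends. Thus $u-Ev\in H^1(\mathbb T^2)$.

Proposition 8 now shows that $H^1\cap D_X$ is dense in $D_X$. Finally, if $w\in H^1$ and $Xw\in H^1$, the mollifications of $w$ converge to $w$ in $D_X$ by Friedrichs' lemma; compare [DZ, Lemma E.45]. ∎

### 5.3. Proof of Proposition 8

In this subsection $\|\cdot\|$ is the $L^2(\mathbb T)$ norm. Fix $v\in\mathcal D_f$ and put

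$$\phi=(1-T)v,\qquad V_j=v-T^jv=\sum_{i=1}^{j}T^{j-i}\phi\in H^1 .$$

If the rotation number is rational, then $f^q=\mathrm{id}$ for some $q$. For smooth $w$, the function $v-q^{-1}\sum_{j<q}T^j(v-w)$ lies in $H^1$ and has coboundary $\phi$. It tends to $v$ as $w\to v$ in $L^2$. This settles the rational case.

Now let $h\circ f=h+\alpha$, where $h$ is a circle homeomorphism and $\alpha$ is irrational. We construct $v_q\in H^1$ such that

$$\|v_q-v\|\to0,\qquad \sup_q\|(1-T)v_q\|_{H^1}<\infty. \tag{6}$$

This suffices. It gives $v_q\to v$ weakly in $\mathcal D_f$, and the weak and norm closures of a subspace coincide.

**Step 1: bounded distortion.** Let $q'<q$ be consecutive continued-fraction denominators of $\alpha$, with $q$ large. We use the standard facts

$$\Big|\alpha-\frac pq\Big|<\frac1{q^2},\qquad \frac1{2q}<\operatorname{dist}(q'\alpha,\mathbb Z)<\frac1q,\qquad |\log Df^{q'}|\le\operatorname{Var}(\log Df).$$

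Here $p$ is coprime to $q$, and the last bound is Denjoy's inequality [H, Ch. VI]. All constants below are independent of $q$.

Fix an $L^2$-Lebesgue point $x_0$ of $v$. Subtracting a constant, assume $v(x_0)=0$. Let

$$J(k)=h^{-1}\big([h(x_0)-k/q,\;h(x_0)+k/q]\big).$$

Set $J=J(4)$, $J_j=f^jJ$, $\ell_j=|J_j|$ and $\ell=\ell_0$, for $0\le j\le q$. Then

$$\varepsilon^2:=\frac1\ell\int_J|v|^2\longrightarrow0\qquad(q\to\infty).$$

We need three facts.

**(F1)** *The arcs $f^jJ(2)$, $0\le j<q$, cover the circle. The arcs $J_j$ have bounded overlap, and boundedly many of them meet $J$. In particular $1\le\sum_{j<q}\ell_j\le C$.*

This holds because $j\alpha$ is within $1/q$ of $jp/q$.

**(F2)** *For $0\le i,j\le q$, we have $Df^{j-i}\asymp\ell_j/\ell_i$ on $J_i$.*

By the chain rule and bounded overlap, the oscillation of $\log Df^{j-i}$ on $J_i$ is at most $C\operatorname{Var}(\log Df)$.

**(F3)** *Every arc $I\subset J(12)$ with $|h(I)|\ge1/q$ has $|I|\asymp\ell$. In particular, $\ell_j\asymp\ell$ whenever $J_j$ meets $J$.*

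Such an $I$ contains an arc with endpoints $y$ and $f^{q'}y$. The images of that arc under $f^{iq'}$, $|i|\le48$, cover $J(12)$. Denjoy's inequality gives $|J(12)|\le C|I|$.

By (F1) and (F2), if $w$ is supported in $J$ and $|d_j|\le1$, then

$$\Big\|\sum_{j<q}d_jT^jw\Big\|^2\le C\sum_{j<q}\frac{\ell_j}{\ell}\|w\|^2\le\frac C\ell\|w\|^2. \tag{7}$$

**Step 2: an approximate solution with localized error.** By (F3), there is a smooth $\chi$ with $0\le\chi\le1$, equal to $1$ on $J(2)$ and supported in $J(3)$, such that $|\chi'|\le C/\ell$. Put

$$\chi_j=T^j\chi,\qquad S=\sum_{j<q}\chi_j\ge1,\qquad R=\sum_{j<q}T^j(\chi v),\qquad r=R/S .$$

By (7), $\|r\|\le C\varepsilon$. Also

$$v-r=S^{-1}\sum_{j<q}\chi_jV_j\in H^1 .$$

Both $(1-T)S=\chi-T^q\chi$ and $(1-T)R=\chi v-T^q(\chi v)$ are supported in $J$. Hence $e:=(1-T)r$ is supported in $J$. Using $TV_{j-1}=V_j-\phi$, we find

$$e=\frac1{TS}\sum_{j=1}^{q}\chi_jV_j-\frac1S\sum_{j=0}^{q-1}\chi_jV_j. \tag{8}$$

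On $J$, only the boundedly many indices with $J_j\cap J\ne\emptyset$ contribute to (8), to $S$ and to $TS$. For these indices, (F2) and (F3) give $|\chi_j'|\le C/\ell$ and

$$\|V_j\|_{L^2(J\cap J_j)}\le\|v\|_{L^2(J)}+\|T^jv\|_{L^2(J_j)}\le C\varepsilon\,\ell^{1/2}.$$

Using Cauchy–Schwarz and (F1) as well,

$$\|V_j'\|_{L^2(J_j)}\le C\sum_{i=1}^j\Big(\frac{\ell_i}{\ell_j}\Big)^{1/2}\|\phi'\|_{L^2(J_i)}\le C\ell^{-1/2}\|\phi'\| .$$

Inserting these bounds in (8), we obtain

$$\|e\|\le C\varepsilon\,\ell^{1/2},\qquad \|e'\|\le C\ell^{-1/2}. \tag{9}$$

**Step 3: spreading the error.** For $0\le j<q$, let

$$c_j=\frac{\ell_j}{\sum_{i<q}\ell_i}\le\ell_j,\qquad d_j=\sum_{j<i<q}c_i\in[0,1].$$

Define the $H^1$ functions $\tilde e=\sum_{j<q}c_jT^je$ and $w=\sum_{j<q}d_jT^je$. Telescoping gives $(1-T)w=e-\tilde e$.

By (7) and (9), $\|w\|+\|\tilde e\|\le C\varepsilon$. By (F1), (F2) and (9),

$$\|\tilde e'\|^2\le C\sum_{j<q}c_j^2\,\frac{\ell}{\ell_j}\,\|e'\|^2\le C\sum_{j<q}\ell_j\le C .$$

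Set $v_q=v-r+w\in H^1$. Then $\|v_q-v\|\le C\varepsilon$ and $(1-T)v_q=\phi-\tilde e$. This proves (6). ∎

The proof of Theorem 1 is complete.

## 6. Dimension three and higher

### 6.1. A family of metrics on a torus bundle

Let $\lambda=3+2\sqrt2$, an eigenvalue of $\left(\begin{smallmatrix}5&2\\2&1\end{smallmatrix}\right)\in SL_2(\mathbb Z)$. Then $\Lambda=\operatorname{diag}(\lambda,\lambda^{-1})$ preserves a lattice $\Gamma\subset\mathbb R^2$. Let $\Gamma^*$ be the lattice of Fourier frequencies of $\mathbb R^2/\Gamma$. Every nonzero $\xi\in\Gamma^*$ has $\xi_1\ne0$, since otherwise $\Lambda^n\xi\to0$.

Let $M^3$ be the quotient of $\mathbb R\times(\mathbb R^2/\Gamma)$ by $(y,x)\mapsto(y+1,\Lambda x)$. Let $Q\ge0$ be smooth, with $Q(y+1)=\lambda^2Q(y)$. Any smooth nonnegative function on $[0,1]$ that vanishes to infinite order at both ends extends to such a $Q$. We obtain a Lorentzian metric on $M^3$:

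$$g_Q=dy^2+2\,dx_1dx_2+Q(y)\,dx_2^2,\qquad \Box=\partial_y^2+2\partial_1\partial_2-Q(y)\partial_1^2 .$$

It is flat when $Q=0$.

**Lemma 9.**

(i) *If $\int_0^1\log Q=-\infty$, then $g_Q$ is complete. Otherwise it has incomplete geodesics of all three causal types.*

(ii) *$\Box$ fails to be ESA if and only if there is $\xi\in\Gamma^*\setminus\{0\}$ such that, with $\kappa=\xi_1$, all solutions of*

$$\psi''+\kappa^2Q\psi=0 \tag{10}$$

*lie in $L^2(0,\infty)$.*

*Proof.* (i) Along a lifted geodesic, the momenta $\xi_1,\xi_2$ and $E=g(\dot\gamma,\dot\gamma)$ are constant, and

$$\dot y^2=E-2\xi_1\xi_2+\xi_1^2Q(y).$$

The geodesic extends as long as $y$ stays bounded. The function $Q$ is bounded for $y\le0$, and

$$\int_0^\infty\frac{dy}{\sqrt{1+Q}}=\int_0^1\sum_{n\ge0}\frac{dy}{\sqrt{1+\lambda^{2n}Q}}\asymp\int_0^1\Big(1+\log_+\frac1Q\Big)dy. \tag{11}$$

If (11) is infinite, the bound $|\dot y|\le C\sqrt{1+Q}$ gives completeness. If it is finite, take any $E$, and choose $\xi_1=1$ and $E-2\xi_2=1$. Then $y$ reaches $+\infty$ in finite time.

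(ii) Write $u=\sum_\xi u_\xi(y)e^{i\xi\cdot x}$. Invariance means $u_\xi(y+1)=u_{\Lambda\xi}(y)$. Thus $L^2(M^3)$ is the orthogonal sum of $L^2(\mathbb T)$, for $\xi=0$, and one copy of $L^2(\mathbb R)$ for each nonzero $\Lambda$-orbit in $\Gamma^*$.

The distributional equation $\Box u=\pm iu$ is equivalent to

$$u_\xi''+(\xi_1^2Q-2\xi_1\xi_2)u_\xi=\pm iu_\xi\qquad\text{for all }\xi.$$

For $\xi=0$ there is no nonzero periodic solution. For $\xi\ne0$ the equation is limit point at $-\infty$, where $Q$ is bounded.

By Weyl's theory [ReS, Appendix to §X.1], a nonzero $L^2(\mathbb R)$ solution therefore exists exactly when $+\infty$ is limit circle. That property does not depend on the spectral parameter, so it is the stated property of (10). ∎

### 6.2. An incomplete metric with ESA wave operator

We use narrow spikes that reflect waves but not particles, an idea from [RR]. Let $\ell_j=4^{-j}$, and let $\varrho\in C_c^\infty(-1,1)$ be nonnegative with integral $1$. On $[0,1]$ put

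$$Q(y)=\exp\Big(-\frac1{\sqrt{y(1-y)}}\Big)+\sum_{j\ge1}\lambda^{-2j^2}\ell_j^{-7}\,\varrho\Big(\frac{y-2\ell_j}{\ell_j^4}\Big).$$

This function is smooth and vanishes to infinite order at $0$ and $1$. Also $\int_0^1\log Q>-\infty$. By Lemma 9(i), $g_Q$ is incomplete in all three causal senses.

Fix $\kappa\ne0$ and a real solution $\psi$ of (10). For large $j$, move the origin to $j^2+2\ell_j$, and write $\ell=\ell_j$ and $\delta=\ell^4$. Since $\lambda^{2j^2}\exp(-(3\ell_j)^{-1/2})\to0$, we have

$$\kappa^2Q\le1\quad\text{on }\ \delta\le|y|\le\ell,\qquad\qquad \beta:=\int_{-\delta}^{\delta}\kappa^2Q\asymp\ell^{-3}.$$

Let $m_j=\|\psi\|_{L^2(-\ell,\ell)}$. On the two outer intervals $|\psi''|\le|\psi|$. The rescaled Sobolev inequality there gives

$$|\psi'(\pm\delta)|\le Cm_j\ell^{-3/2}. \tag{12}$$

Since $Q\geq0$, there is $y_*\in[-\delta,\delta]$ with $\psi'(-\delta)-\psi'(\delta)=\beta\,\psi(y_*)$. Hence $|\psi(y_*)|\le Cm_j\ell^{3/2}$.

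Put $K=\max_{[-\delta,\delta]}|\psi|$. By (10), $|\psi'|\le|\psi'(\delta)|+\beta K$ on $[-\delta,\delta]$. Therefore

$$K\le|\psi(y_*)|+2\delta\big(|\psi'(\delta)|+\beta K\big).$$

As $\delta\beta\to0$, this yields

$$|\psi(\delta)|\le K\le Cm_j\ell^{3/2}. \tag{13}$$

If $\psi\in L^2(0,\infty)$, then $m_j\to0$. By (12) and (13), the constant Wronskian of any two such solutions is zero. So (10) never has two independent $L^2$ solutions, and $\Box$ is ESA by Lemma 9(ii).

The same conclusions hold for $\epsilon Q$, for every $\epsilon>0$.

### 6.3. A complete metric whose wave operator is not ESA

**Construction.** Choose $z\in C^\infty[0,1]$ with $z'>0$ on $(0,1)$, $z'(1-y)=z'(y)$, and

$$z(y)=\exp(\sqrt y-1/y)\qquad(0<y\le1/4).$$

Fix $\kappa=\xi_1$ for some nonzero $\xi\in\Gamma^*$. Set

$$k_n=\frac{\pi\lambda^{n+1}}{4(\lambda+1)z(1/2)},\qquad \kappa^2Q(n+y)=k_n^2\,z'(y)^2\quad(n\in\mathbb Z,\ 0\le y\le1).$$

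Since $\log Q\sim-2/y$ as $y\downarrow0$, the metric $g_Q$ is complete. Taking $|\kappa|$ large makes it as close to flat as we wish.

The numbers $p_n=(\lambda^{n+1}+\lambda^{-n})/(\lambda+1)$ satisfy $p_{-1}=p_0=1$ and $p_{n+1}=6p_n-p_{n-1}$. They are therefore integers congruent to $1$ modulo $4$. This gives the resonance condition

$$k_nz(1/2)\in\frac\pi4+\pi\mathbb Z+O(k_n^{-1})\qquad(n\to\infty). \tag{14}$$

By Lemma 9(ii), the next proposition shows that $\Box$ is not ESA.

**Proposition 10.** *For this $Q$ and $\kappa$, every solution of (10) satisfies $\int_n^{n+1}|\psi|^2=O(n^{-5/4})$ as $n\to\infty$.*

*Proof.* We may take $\psi$ real and $n$ large. Write $k=k_n$ and $N=N_n=\log k_n\asymp n$.

**Step 1: comparison functions.** On $(0,1/2]$, put

$$t=-\log z,\qquad \rho=|t'|^{-1/2},\qquad W=\rho''/\rho .$$

Near $0$ we have $t=1/y-\sqrt y$ and $\rho=y(1+\tfrac12y^{3/2})^{-1/2}$. Thus

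$$\rho\asymp y,\qquad |W|\le Cy^{-1/2},\qquad W\rho^2=-\tfrac{15}{16}y^{3/2}+O(y^3). \tag{15}$$

With the Bessel functions $J_0,Y_0$, define

$$u_1=\rho\,J_0(kz),\qquad u_2=-\tfrac\pi2\,\rho\,Y_0(kz).$$

The functions $J_0(ke^{-t})$ and $Y_0(ke^{-t})$ solve $\Phi_{tt}+k^2e^{-2t}\Phi=0$. Changing variables gives

$$u_i''+k^2z'^2u_i=Wu_i.$$

We use the following standard expansions [W], which may be differentiated. As $s\to0$, with $\gamma_E$ Euler's constant,

$$J_0(s)=1+O(s^2),\qquad \tfrac\pi2Y_0(s)=\log(s/2)+\gamma_E+O(s^2|\log s|).$$

As $s\to\infty$,

$$J_0(s)+iY_0(s)=\sqrt{2/(\pi s)}\;e^{i(s-\pi/4)}\big(1+O(1/s)\big).$$

Let $L_n=\log(k_n/2)+\gamma_E=N+O(1)$. Since $\rho t=(1-y^{3/2})(1+\tfrac12y^{3/2})^{-1/2}$ near $0$, the $u_i$ are $C^1$ up to $0$, with

$$u_1(0)=0,\quad u_1'(0)=1,\quad u_2(0)=1,\quad u_2'(0)=-L_n. \tag{16}$$

In particular $u_1'u_2-u_1u_2'=1$. At $y=1/2$, condition (14) gives

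$$u_1=O(k^{-1/2}),\quad u_1'=O(k^{-1/2}),\quad u_2=O(k^{-3/2}),\quad u_2'=O(k^{1/2}). \tag{17}$$

**Step 2: integral estimates.** With all integrals over $(0,1/2)$, we claim that

$$\int u_1^2=O(N^{-3}),\qquad \int u_2^2=O(N^{-1}), \tag{18}$$

$$\int|W|u_1^2=O(N^{-5/2}),\qquad \int|Wu_1u_2|=O(N^{-3/2}),\qquad \int|W|u_2^2=O(N^{-1/2}), \tag{19}$$

$$\int Wu_1^2=-\tfrac38N^{-5/2}+O(N^{-7/2}). \tag{20}$$

Note that $kz=e^{N-t}$. It equals $1$ at a point $y_*=N^{-1}(1+O(N^{-3/2}))$. Since $y\asymp(1+|t|)^{-1}$ and $|dy|=\rho^2|dt|$, for each fixed $a\ge0$ we have

$$\int y^ae^{-|t-N|}\,dy=O(N^{-a-2}). \tag{21}$$

For $y\ge y_*$, we have $u_i^2\le Cy^2e^{-|t-N|}$. By (21), this region contributes $O(N^{-4})$ to (18) and $O(N^{-7/2})$ to (19) and (20).

For $y\le y_*$, we have $|u_1|\le Cy$ and $|u_2|\le Cy(1+t-N)\le C$. This proves (18) and (19). In the same region $u_1^2=\rho^2(1+O(e^{-|t-N|}))$, so (15) and (21) give (20).

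**Step 3: the transfer matrix.** For $0\le y\le1/2$, with $\psi$ evaluated at $n+y$, put

$$A=\psi'u_2-\psi u_2',\qquad B=\psi u_1'-\psi'u_1 .$$

Then $\psi=Au_1+Bu_2$ and $\psi'=Au_1'+Bu_2'$. Differentiation gives

$$\binom AB'=W\begin{pmatrix}-u_1u_2&-u_2^2\\ u_1^2&u_1u_2\end{pmatrix}\binom AB. \tag{22}$$

In the variables $(A/N,B)$, the coefficient matrix has $L^1$ norm $O(N^{-3/2})$ by (19). In these variables the propagator is therefore the identity, plus the integral of the coefficient matrix, plus $O(N^{-3})$.

Returning to $(A,B)$ and using (20), the propagator $P$ from $0$ to $1/2$ satisfies $\det P=1$ and

$$P=\begin{pmatrix}1+O(N^{-3/2})&O(N^{-1/2})\\ -\tfrac38N^{-5/2}+O(N^{-7/2})&1+O(N^{-3/2})\end{pmatrix}.$$

Define $(\tilde A,\tilde B)$ in the same way from the reflected solution $y\mapsto\psi(n+1-y)$. By the symmetry of $z'$, this pair also solves (22).

At $y=1/2$ we have $\tilde A=A-2\psi'u_2$ and $\tilde B=-B+2\psi u_1'$. By (17), the passage from $(A,B)$ to $(\tilde A,\tilde B)$ at that point has matrix $D+O(k^{-1})$, where $D=\operatorname{diag}(1,-1)$.

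Let $(A_n,B_n)$ be the value of $(A,B)$ at $y=0$. By (16),

$$A_n=\psi'(n)+L_n\psi(n),\qquad B_n=\psi(n),$$

$$\tilde A(0)=-\psi'(n+1)+L_n\psi(n+1),\qquad \tilde B(0)=\psi(n+1).$$

Consequently

$$\binom{A_{n+1}}{B_{n+1}}=\begin{pmatrix}-1&L_n+L_{n+1}\\0&1\end{pmatrix}P^{-1}\big(D+O(k^{-1})\big)P\binom{A_n}{B_n}.$$

Since $\det P=1$,

$$P^{-1}DP=\begin{pmatrix}1+2P_{12}P_{21}&2P_{12}P_{22}\\-2P_{11}P_{21}&-1-2P_{12}P_{21}\end{pmatrix}.$$

The term $k^{-1}=e^{-N}$ is smaller than every power of $1/N$, so we obtain

$$\binom{A_{n+1}}{B_{n+1}}=-\begin{pmatrix}1+O(N^{-3/2})&2N+O(1)\\ -\tfrac34N^{-5/2}+O(N^{-7/2})&1+O(N^{-3/2})\end{pmatrix}\binom{A_n}{B_n}. \tag{23}$$

**Step 4: an almost conserved quantity.** Write

$$A_n=(-1)^n\sqrt{8/3}\;N_n^{7/8}a_n,\qquad B_n=(-1)^nN_n^{-7/8}b_n .$$

Since $N_{n+1}=N_n+\log\lambda$, equation (23) becomes

$$\binom{a_{n+1}}{b_{n+1}}=\left[\begin{pmatrix}1-\sigma_n&\omega_n\\-\omega_n&1+\sigma_n\end{pmatrix}+O(n^{-3/2})\right]\binom{a_n}{b_n},$$

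where $\omega_n=\sqrt{3/2}\,N_n^{-3/4}$ and $\sigma_n=\tfrac78(\log\lambda)N_n^{-1}$.

Put $H_n=a_n^2+b_n^2$. Then

$$H_{n+1}-H_n=2\sigma_n(b_n^2-a_n^2)+O(n^{-3/2})H_n,$$

$$a_{n+1}b_{n+1}-a_nb_n=\omega_n(b_n^2-a_n^2)+O(n^{-3/2})H_n .$$

The ratio $\sigma_n/\omega_n$ is a constant times $N_n^{-1/4}$. It tends to zero, with increments $O(n^{-5/4})$. Hence

$$\mathcal E_n=H_n-2\,\frac{\sigma_n}{\omega_n}\,a_nb_n$$

satisfies $\mathcal E_n\asymp H_n$ and $\mathcal E_{n+1}\le(1+Cn^{-5/4})\mathcal E_n$ for large $n$. So $H_n$ is bounded.

It follows that $|A_n|/N+|B_n|\le CN^{-1/8}$. By Step 3, the same bound holds for $(A,B)$ and $(\tilde A,\tilde B)$ throughout $[0,1/2]$. By (18),

$$\int_n^{n+1}\psi^2\le CN^{-1/4}\int_0^{1/2}\big(N^2u_1^2+u_2^2\big)\,dy\le CN^{-5/4}.\qquad∎$$

*Proof of Theorem 2.* Sections 6.2 and 6.3 give $g_1$ and $g_2$ on $M^3$. Take the product with a flat torus of arbitrary dimension and signature, and change the overall sign if necessary. This produces every indefinite signature in every dimension $n\ge3$.

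The completeness properties persist. Fourier expansion on the torus only adds real constants to $\Box$, so the product has an ESA wave operator exactly when $M^3$ does. ∎

### 6.4. Proof of Theorem 3

On $M^3$ take the real-analytic Lorentzian metric

$$g=dy^2-\lambda^{-2y}dx_1^2+2\cos(2\pi y)\,dx_1dx_2+\lambda^{2y}\sin^2(2\pi y)\,dx_2^2 .$$

Its determinant is $-1$. A lifted geodesic with momenta $\xi_1,\xi_2$ and $E=g(\dot\gamma,\dot\gamma)$ satisfies $\dot y^2+V(y)=E$ and $\ddot y=-V'(y)/2$, where

$$V(y)=-\lambda^{2y}\sin^2(2\pi y)\,\xi_1^2+2\cos(2\pi y)\,\xi_1\xi_2+\lambda^{-2y}\xi_2^2 .$$

Suppose the geodesic is timelike or null, so that $E\le0$.

- If $\xi_2\ne0$, then $V>0$ on all of $\mathbb Z$ or on all of $\frac12+\mathbb Z$. The coordinate $y$ cannot reach these points.
- If $\xi_2=0$, then $V=V'=0$ on $\mathbb Z$. If $y$ takes an integer value, then $\dot y=0$ there, and $y$ is constant.

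In both cases $y$ is bounded, so the geodesic is complete.

Now take $E=1$ and $\xi=(1,0)$. Then $\dot y^2=1+Q(y)$, with $Q=\lambda^{2y}\sin^2(2\pi y)$. Since $\int_0^1\log Q>-\infty$, (11) shows that this spacelike geodesic is incomplete.

For $n>3$, take the product with a flat Riemannian torus. Timelike and null geodesics of the product project to geodesics of $M^3$ with $E\le0$, so they are complete. The incomplete spacelike geodesic persists. ∎
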